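\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}

\begin{document}
\title[Flow past a body with the Navier boundary condition]
{The Inviscid Limit for All Time and the Critical Slip Length for
Flow Past a Body with the Navier Boundary Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider axisymmetric incompressible flow past a smooth convex body of revolution in $\R^3$ under the kinematic and Navier boundary conditions, with viscosity $\mu$ and slip length $\zeta$. We first prove that, for every fixed $\zeta\in(0,\infty]$, the solution of the Navier-Stokes equations starting from the potential flow converges to that flow as $\mu\to0$, uniformly in space and uniformly on the whole time interval $[0,\infty)$. The flow never separates, and its drag obeys Levich's formula at every instant. We then determine how much slip is needed to prevent separation. Steady attached flows close to the potential flow exist when $\zeta\ge C\mu^{1/6}$, and do not exist when $\zeta\le c\mu^{1/6}|\log\mu|^{-2}$.
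\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the flow of a slightly viscous incompressible fluid past a rigid body on which the fluid can slip. Let $K\subset\R^3$ be a compact convex body of revolution about the $z$-axis with smooth boundary $\Gamma$, and let $\Omega=\R^3\setminus K$. The velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u=\mu\Delta u-\nabla p,\quad \nabla\cdot u=0
\quad\text{in }\Omega,\qquad u\to e_z\quad\text{as }|x|\to\infty,
\end{equation}
where $\mu>0$ is the viscosity. On $\Gamma$ we impose the kinematic and Navier conditions
\begin{equation}\label{BC}
u\cdot n=0,\qquad 2(Du\,n)^{\Vert}=\frac1\zeta\,u .
\end{equation}
Here $n$ is the unit normal pointing into the fluid, $Du$ is the symmetric gradient, $\Vert$ denotes the tangent part, and $\zeta\in(0,\infty]$ is the slip length. The corresponding inviscid flow is d'Alembert's potential flow $U=\nabla\varphi$, which is divergence-free, is tangent to $\Gamma$, and tends to $e_z$. A body set in motion impulsively gives the initial condition
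\begin{equation}\label{IC}
u|_{t=0}=U .
\end{equation}
All flows in this paper are axisymmetric and have no swirl.

On a bounded time interval, the inviscid limit under \eqref{BC} is well understood. Convergence in $L^2$ was proved by Clopeau-Mikeli\'c-Robert \cite{CMR} in two dimensions, and by Iftimie-Planas \cite{IP} and Chen-Qian \cite[Section 6]{CQ} in three. Iftimie-Sueur \cite{IS} described the boundary layer, and Masmoudi-Rousset \cite{MR} obtained uniform regularity and convergence in $L^\infty$. If the slip length depends on the viscosity, the boundary layer becomes nonlinear at $\zeta\sim\mu^{1/2}$ (see \cite{WWX}), and convergence in $L^2$ persists as long as $\mu/\zeta\to0$ (see \cite{Pa}). The energy estimates behind these results rely on Gronwall's inequality. Even for the steady flow $U$, they give no information after a time of order $|\log\mu|$.

The classical questions on flow past a body concern later times. The wall keeps producing vorticity, and one wants to know whether it is washed away or gathers into an eddy which changes the whole flow. The steady form of this question is among the problems listed by Yudovich \cite{Yu}. For a sphere with $\zeta=\infty$, Levich \cite{Le} computed the drag by assuming that the flow stays nearly potential. Moore \cite{Mo} supported this by a formal expansion, which contains a region of size $\mu^{1/6}$ at the rear stagnation point. See \cite{KRGS} for the circular cylinder, and \cite{Leal,LLM} for physical and numerical studies of how slip suppresses separation. Steady inviscid limits have recently been justified for flows without stagnation points, by Chen-Wang-Wang \cite{CWW} in a periodic channel with the Navier condition and by Pan-Zhao \cite{PZ} outside a rotating disc. Hishida \cite{Hi} studied the large-time decay of the exterior Oseen flow under \eqref{BC} at fixed viscosity. We know of no earlier proof of an inviscid limit past a body that is uniform in time, nor of the amount of slip at which separation sets in. The purpose of this paper is to obtain both for axisymmetric flows.

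In Section 2, we write \eqref{BC} in terms of the vorticity, as in \cite{CQ}. We combine this with the equation for $\omega_\theta/r$ of Ukhovskii-Yudovich \cite{UY} and with the passage to five dimensions used for vortex rings by Ni \cite{Ni}. As long as the flow along the wall is not reversed, the vorticity has one sign. In Section 3, we bound $u-U$ by the maximum and the impulse of the vorticity, in the spirit of Feng-\v Sver\'ak \cite{FS}.

In Section 4, we prove estimates that are uniform in time. The central one is a differential inequality for the impulse, weighted by a function that decreases along the potential flow and is singular at the stagnation points. Its nonlinear term is controlled by the energy of $u-U$, which is much smaller than the impulse. Weighted moments of a one-signed vorticity are a familiar tool for the Euler equations (cf. \cite{ISG}). We must also prevent the wake from merging into vortex rings fast enough to return to the body. For this we use a local energy inequality, the energy entering the velocity bound as in Lim-Jeong \cite{LJ}, and a decay estimate of Nash type.

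In Section 5, we deduce the first main result (Theorem \ref{th-global}): for every fixed $\zeta\in(0,\infty]$, the solution of \eqref{NS}--\eqref{IC} satisfies
\begin{equation}\label{main-1}
\sup_{0\le t<\infty}\|u(t,\cdot)-U\|_{L^\infty(\Omega)}\to0\qquad\text{as }\mu\to0 ,
\end{equation}
at an algebraic rate. Moreover, uniformly in $t>0$, the drag equals
\begin{equation*}
\mu\int_\Gamma\Big(2\kappa+\frac1\zeta\Big)|U|^2+o(\mu),
\end{equation*}
where $\kappa$ is the curvature of the meridian. For the unit sphere with $\zeta=\infty$, this is Levich's value $12\pi\mu$.

Finally, in Section 6, we let $\zeta$ and $\mu$ tend to zero together and prove the second main result (Theorems \ref{th-att} and \ref{th-sep}). If $\zeta\ge C\mu^{1/6}$, there is a steady solution close to $U$ without closed streamlines. If $\zeta\le c\mu^{1/6}|\log\mu|^{-2}$, every steady solution close to $U$ contains a standing eddy. The critical exponent for separation is therefore $1/6$, and separation begins while the boundary layer along the wall is still weak.

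\section{The Navier boundary condition for axisymmetric flows}

In this section we fix the notation and reduce the problem to a scalar one. The letters $C$ and $c$ denote positive constants that depend only on $K$ and, in Sections 4--5, on a parameter $\sigma$. They never depend on $\mu$, $\zeta$, or $t$. We write $A\approx B$ if $cB\le A\le CB$, and set
\[
\jx=(1+|x|^2)^{1/2},\qquad \ve=\sqrt\mu,\qquad \beta=2\kappa+\frac1\zeta,\qquad b=1+\frac1\zeta .
\]
By convexity, $0\le\beta\le Cb$.

Let $(r,\theta,z)$ be cylindrical coordinates. The axis meets $\Gamma$ at the front pole $P_-$ and the rear pole $P_+$. We take $P_+$ as the origin, so that $K\subset\{z\le0\}$. Let $d$ be the distance to $\Gamma$, and let $\rho=\min\{1,|x-P_-|,|x-P_+|\}$.

A function of $(r,z)$ is also regarded as a function of $X=(y,z)\in\R^4\times\R$ with $r=|y|$. Then $\Omega$ becomes the exterior $\Omega_5$ of a smooth convex body in $\R^5$, with Laplacian
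\[
\Delta_5=\partial_r^2+\frac3r\partial_r+\partial_z^2=\Delta+\frac2r\partial_r .
\]
We normalize the Lebesgue measure of $\R^5$ so that $dX=r^2dx$ for such functions.

A divergence-free field tangent to $\Gamma$ has a stream function $\psi=r^2\chi$ with $\chi|_\Gamma=0$:
\begin{equation}\label{vel}
u=u[\chi]:=(2\chi+r\partial_r\chi)\,e_z-r\partial_z\chi\,e_r,\qquad
u\cdot\nabla\psi=0,\qquad |\nabla\psi|=r|u| .
\end{equation}
Its vorticity is $\omega=-rq\,e_\theta$, where $q=\Delta_5\chi$. We put
\[
\LL=u\cdot\nabla-\mu\Delta_5 .
\]
This operator has regular coefficients in $\Omega_5$, so the maximum principle requires no condition on the axis. Since $\Delta_5(r^2\chi)=r^2q+4u_z$, where $u_z=u\cdot e_z$, we have
\begin{equation}\label{Lpsi}
\LL\psi=-\mu(r^2q+4u_z),\qquad \LL(\psi+4\mu z)=-\mu r^2q .
\end{equation}

\begin{proposition}\label{prop-red}
A smooth field $u=u[\chi]$ with $\chi|_\Gamma=0$ satisfies the differential equations in \eqref{NS} and the conditions \eqref{BC} if and only if
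\begin{equation}\label{qeq}
\partial_tq+\LL q=0\quad\text{in }\Omega_5,\qquad q=\beta\,\partial_n\chi\quad\text{on }\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
The first equation is the vorticity equation. It determines a pressure because $\Omega$ is simply connected. Let $\mathbf t=n_re_z-n_ze_r$. On $\Gamma$, we have $u\cdot\mathbf t=r\partial_n\chi$, and differentiating $u\cdot n=0$ gives $\partial_{\mathbf t}u\cdot n=-\kappa\,u\cdot\mathbf t$. Hence
\[
rq=\partial_nu\cdot\mathbf t-\partial_{\mathbf t}u\cdot n=2(Du\,n)\cdot\mathbf t+2\kappa\,u\cdot\mathbf t ,
\]
which shows the equivalence of the boundary conditions.
\end{proof}

The potential flow is $U=u[\chi_0]$, where $\chi_0$ is harmonic in $\Omega_5$, vanishes on $\Gamma$, and tends to $1/2$. We write $\Psi=r^2\chi_0$ and normalize $\varphi(P_+)=0$.

\begin{lemma}\label{le-pot}
The potential flow has the following properties.
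\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item $\chi_0\approx\min\{d,1\}$, $\partial_n\chi_0\approx1$ on $\Gamma$, and $|\nabla^j(\chi_0-\frac12)|\le C\jx^{-3-j}$ for $j\le3$.
\item $U_z>0$ in $\Omega$ and $|U|\approx\rho$. If $z$ is measured from a pole $P$, then near $P$
\[
\varphi-\varphi(P)=k\big(z^2-\tfrac12r^2\big)+O(\rho^3),\qquad U=k(2z\,e_z-r\,e_r)+O(\rho^2),\qquad k\ne0 .
\]
\item The map $(\varphi,\Psi)$ is a homeomorphism of the closed meridian section of $\Omega$ onto $\R\times[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Hopf's lemma and the decay of harmonic functions. The function $U_z$ is harmonic in $\Omega$, tends to $1$, and equals $rn_r\partial_n\chi_0\ge0$ on $\Gamma$. Hence it is positive in $\Omega$. Since $|U|=r\partial_n\chi_0$ on $\Gamma$, the poles are the only zeros of $U$. The expansions follow from \eqref{vel} with $k=\partial_z\chi_0(P)$. The map in (iii) is proper, has a non-vanishing Jacobian in the interior, and sends the boundary monotonically onto $\R\times\{0\}$. It is therefore a homeomorphism.
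\end{proof}

If $|u-U|\le\delta|U|$ on a level line of $\varphi$, with $\delta<1$, then \eqref{vel} shows that $\psi$ increases with $\Psi$ along this line, and that
\begin{equation}\label{psi-comp}
|\psi-\Psi|\le\delta\Psi
\end{equation}
on it.

\begin{definition}
A flow is called attached if $\psi\ge0$ in $\Omega$.
\end{definition}

If $u\to e_z$, then $\chi\to1/2$ at infinity. Thus a flow that is not attached has a bounded region $\{\psi<0\}$, in which almost every level line of $\psi$ is a closed streamline. On the other hand, if $|u-U|\le\frac12|U|$ everywhere, then the flow is attached. It has no closed streamlines either, because $u\cdot\nabla\varphi>0$ in $\Omega$.

\section{Elliptic estimates for the velocity}

Let $G(X,X')\ge0$ be the Dirichlet Green function of $-\Delta_5$ in $\Omega_5$. Given $q$, we set
\begin{equation}\label{BS}
g=\int_{\Omega_5}G(\cdot,X')q(X')\,dX',\qquad \chi=\chi_0-g,\qquad v=u-U=-u[g].
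\end{equation}
Fix $R_0\ge4$ such that $K\subset B_{R_0/2}$ and $|U-e_z|\le1/20$ outside $B_{R_0}$. In this section, $s=|X-X'|$.

\begin{lemma}\label{le-ker}
Let $q\ge0$. In $B_{R_0}$, we have $g/\chi_0+|v|/|U|\le C\sup_{B_{R_0}}|\nabla g|$ and
\begin{equation}\label{ker-a}
|\nabla g(X)|\le C\int_{|X'|\le2R_0}\min\{s^{-4},\chi_0s^{-5}\}\,q\,dX'+C\int_{|X'|\ge2R_0}s^{-3}q\,dX' .
\end{equation}
Outside $B_{R_0}$, with $r=r(X)$,
\begin{equation}\label{ker-b}
g(X)+|v(X)|\le C\int(s^{-3}+rs^{-4})\,q\chi_0\,dX' .
\end{equation}
\end{lemma}

\begin{proof}
We have $G\le Cs^{-3}$. The gradient estimate up to the boundary for harmonic functions, applied first in $X'$ and then in $X$, gives
\[
G+\min\{s,\langle X\rangle\}\,|\nabla_XG|\le Cs^{-3}\min\Big\{1,\frac{\chi_0(X')}{\min\{s,1\}}\Big\}.
\]
The assertions follow, since $|v|\le2g+r|\nabla g|$, and since $r+d\le C\rho$ in $B_{R_0}$.
\end{proof}

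We define the impulse and the energy in a ball by
\[
I(L)=\int_{\Omega\cap B_L}q\Psi\,dx=\int_{\Omega_5\cap B_L}q\chi_0\,dX,\qquad E(L)=\int_{\Omega\cap B_L}|v|^2dx .
\]

\begin{proposition}\label{prop-ell}
Let $q$ decay exponentially and satisfy $0\le q\le Cb$. Suppose that $I(L)\le mL$ for all $L\ge1$, where $m\le b$. Put $\delta_0=b^{5/6}m^{1/6}$. Then
\begin{equation}\label{near}
\frac g{\chi_0}+\frac{|v|}{|U|}\le C\delta_0\jx^{2/5},\qquad \int_\Omega|v|^2\jx^{-3}dx\le C\delta_0m .
\end{equation}
Let $|x|=L\ge R_0$, let $Q$ be the supremum of $q$ on $\{L/2\le|x'|\le2L\}$, and let $J=I(2L)$. Then
\begin{equation}\label{far}
g(x)+|v(x)|\le\frac{Cm}{L^2}+C\min\Big\{Q^{3/5}J^{2/5},\ \Big(\frac{QJ}r\Big)^{1/2}+\frac J{r^3}\Big\}.
\end{equation}
If in addition $g\le\delta\chi_0$, then
\begin{equation}\label{EI}
E(L)\le C\delta mL\qquad\text{for all }L\ge1 .
\end{equation}
\end{proposition}

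\begin{proof}
Splitting the first integral in \eqref{ker-a} at $s=\lambda\le1$ gives $|\nabla g|\le C(b\lambda+m\lambda^{-5})$. With $\lambda=(m/b)^{1/6}$, this proves the first part of \eqref{near} in $B_{R_0}$.

In \eqref{ker-b}, the complement of the shell $\{L/2\le|X'|\le2L\}$ contributes at most $CmL^{-2}$. The part of the shell where $s\ge r/2$ contributes at most
\[
C\int s^{-3}q\chi_0\,dX'\le C\min\{Q^{3/5}J^{2/5},\,Jr^{-3}\}.
\]
Where $s\le r/2$, we first integrate over the spheres $|y'|=r'$. This replaces $s^{-4}dX'$ by at most $Cs_2^{-1}dr'dz'$, where $s_2\le r/2$ is the distance in the meridian plane. In this disc $\int q\chi_0\,dr'dz'\le CJr^{-3}$. So the contribution is at most
\[
C\min\{Qr^2,(QJ/r)^{1/2}\}\le CQ^{3/5}J^{2/5}.
\]
This proves \eqref{far}. As $b^{3/5}m^{2/5}\le\delta_0$, the first part of \eqref{near} follows everywhere.

The weight $k=(1+|X|^2/L^2)^{-1}$ satisfies $-\Delta_5k\ge2k^2/L^2$ and $|\nabla k|\le k/L$. Multiplying $-\Delta_5g=q$ by $kg$ gives
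\[
\int\big(k|\nabla g|^2+L^{-2}k^2g^2\big)dX\le\int kqg\,dX .
\]
Now $|v|^2dx\le C(|\nabla g|^2+g^2/r^2)\,dX$. Hardy's inequality in $y\in\R^4$, applied to $kg$ extended by zero, therefore yields
\[
E(L)\le C\int kqg\,dX .
\]
We sum over dyadic shells. The bound $g\le\delta\chi_0$ gives \eqref{EI}. The first part of \eqref{near} gives $E(L)\le C\delta_0mL^{7/5}$, which implies the second part of \eqref{near}.
\end{proof}

For steady flows we shall use the following estimate for a thin layer and its wake.

\begin{lemma}\label{le-layer}
If $0\le q\le(1+\Psi/\ve)^{-5/4}$ and $\mu\le1$, then $|v|\le C\mu^{1/6}|U|$. If also $q\to0$ at infinity, then $v\to0$ at infinity.
\end{lemma}

\begin{proof}
In $B_{2R_0}$ we have $\Psi\ge cr^2d$. By convexity, $r$ does not decrease along the normals of $\Gamma$. Thus the integral of $q$ along the part in $B_{2R_0}$ of the normal issued from $\xi\in\partial\Omega_5$ is at most $C\ve/r(\xi)^2$. Since $\partial\Omega_5$ has dimension four,
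\[
\int_{B_\lambda(X)\cap B_{2R_0}}q\,dX'\le C\min\{\lambda^5,\ve\lambda^2\}.
\]
Summing over dyadic $\lambda$, we bound the first integral in \eqref{ker-a} by $C\ve^{1/3}=C\mu^{1/6}$. We also see that the set $\{d\le1\}$ contributes at most $C\ve|X|^{-3}$ to \eqref{ker-b}.

On $\{d\ge1\}$, we have $q\le C(1+r^2/\ve)^{-5/4}$. After integration in $z'$, the remaining terms are at most
\[
C\int_{\R^4}\Big(\frac1{|y-y'|^2}+\frac{|y|}{|y-y'|^3}\Big)\Big(1+\frac{|y'|^2}\ve\Big)^{-5/4}dy'\le C\ve\Big(1+\frac{|y|^2}\ve\Big)^{-1/4}.
\]
This proves the estimate. The last assertion follows from this bound when $r\to\infty$, and from dominated convergence when $r$ stays bounded.
\end{proof}

\section{Estimates uniform in time}

We begin with the local theory, which is standard.

\begin{lemma}\label{le-local}
If $|q_0|\le M_0e^{-|x|}$, then problem \eqref{qeq}, \eqref{BS} with initial value $q_0$ has a unique solution on an interval $[0,T_0]$, where $T_0>0$ depends only on $M_0$, $\mu$, $\zeta$, and $K$. The function $e^{|x|}q$ is bounded, $q\in C([0,T_0];L^1(\Omega_5))$, and the solution is smooth for $t>0$.
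\end{lemma}

\begin{proof}
Consider the functions $q\in C([0,T_0];L^1)$ with $|q|\le Me^{-|x|}$ and $\|q(t)-q_0\|_{L^1\cap L^6}\le1$. By Lemma \ref{le-ker}, the boundary value $\beta\partial_n\chi$ is bounded independently of $M$, and $|u|\le C(M)$. The solution of the linear Dirichlet problem with this drift and this boundary value is bounded by $M_1e^{C(M)t-\jx}$, with $M_1$ independent of $M$. By interior parabolic estimates, these solutions form a precompact set in $C([0,T_0];L^1)$. Schauder's theorem applies if $M$ is large and $T_0$ is small. The resulting $v$ is bounded and has finite energy. It is therefore unique by the energy method, and smooth for $t>0$ by the usual regularity theory.
\end{proof}

The same barrier shows that the solution continues as long as $u$ and $q$ remain bounded. By Lemma \ref{le-ker}, the quantities $\sup_\Omega|v|/|U|$ and $\sup_{L\ge1}I(L)/L$ are continuous in time.

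For the rest of this section, we fix $0<\sigma\le1/600$, take $\mu$ small, and assume $\zeta\ge\mu^{1/6-4\sigma}$. We put
\begin{equation}\label{param}
\delta=\mu^\sigma,\qquad m=b\mu^{1-\sigma},\qquad \delta_0=b^{5/6}m^{1/6}=b\mu^{(1-\sigma)/6}.
\end{equation}
Then $b\mu=\delta m$ and $m\le\delta_0\le2\mu^{3\sigma}$. Let $u$ be the solution with $q_0=0$, and suppose that, on a bounded interval $[0,T]$,
\begin{equation}\label{boot}
|v|\le\delta|U|\quad\text{in }\Omega,\qquad I(L)\le mL\quad\text{for all }L\ge1 .
\end{equation}
Then $\partial_n\chi\approx1$ on $\Gamma$, so that $0\le q\le Cb$ by the maximum principle. Also, $g\le\delta\chi_0$ by \eqref{psi-comp}. Hence all the conclusions of Proposition \ref{prop-ell} hold. The constants below do not depend on $T$.

\subsection{Confinement of the vorticity}

Let $\CC=B_{16R_0}\cup\{z\ge|x|/2\}$.

\begin{lemma}\label{le-conf}
Outside $\CC$, we have $q\le Cb\,e^{-c|x|/\mu}$.
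\end{lemma}

\begin{proof}
The function $S=z-\frac34|x|+2R_0$ is nonnegative in $B_{R_0}$. Outside this ball, $|u-e_z|\le1/10$, so that $u\cdot\nabla S\ge3/40$. Moreover, $\Delta_5S\le0$ and $|\nabla S|\le7/4$. Thus $e^{S/(50\mu)}$ is a supersolution outside $B_{R_0}$, and $q\le Cb\,e^{S/(50\mu)}$. Finally, $S\le-|x|/8$ outside $\CC$.
\end{proof}

\subsection{The impulse}

The potential $\varphi$ increases along $U$ at the rate $|U|^2\approx\rho^2$, which is too slow near the poles. The next lemma supplies a better function.

\begin{lemma}\label{le-lyap}
There is an axisymmetric function $\Lambda$, smooth away from the poles, such that $c|x|-C\le\Lambda\le C\jx$, $|\nabla^j\Lambda|\le C\rho^{-j}\jx^{1-j}$ for $j=1,2$, and
\[
U\cdot\nabla\Lambda\ge c\rho^{2\sigma}\qquad\text{in }\Omega\cap\CC .
\]
\end{lemma}

\begin{proof}
Near a pole $P$, measure $z$ from $P$ and set $N=z^2+r^2/2$ and $\Lambda_P=(\varphi-\varphi(P))N^{\sigma-1}$. By Lemma \ref{le-pot}, to leading order,
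\[
|U|^2=k^2(4z^2+r^2),\qquad|\varphi-\varphi(P)|\le|k|N,\qquad U\cdot\nabla N=k(4z^2-r^2).
\]
Therefore, in a small neighborhood of $P$,
\[
U\cdot\nabla\Lambda_P\ge N^{\sigma-1}\big(\sigma|U|^2-C\rho^3\big)\ge c\rho^{2\sigma}.
\]
Cut off the two functions $\Lambda_P$ within these neighborhoods, and add $A\varphi$ with $A$ large. This gives the required inequality in all of $\Omega$. Since $\varphi\ge|x|/2-C$ in $\CC$, we obtain the lower bound for $\Lambda$ by adding a smooth nonnegative function that vanishes in $\CC$ and is homogeneous of degree one near infinity.
\end{proof}

\begin{proposition}\label{prop-imp}
For $0\le t\le T$ and $L\ge1$,
\begin{equation}\label{imp}
I(L)\le C\mu^{2\sigma/3}\,m\min\{L,t\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $h=e^{-\Lambda/L}$, $\vartheta=\chi_0h$, and $M(t)=\int q\vartheta\,dX=\int q\Psi h\,dx$. Then $I(L)\le CM$ and $h\le Ce^{-c|x|/L}$. In \eqref{qeq}, we integrate the transport term by parts with respect to $dx$, and the viscous term with respect to $dX$. Since $U\cdot\nabla\Psi=0$, this gives
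\begin{equation}\label{M-eq}
\begin{split}
M'={}&-\frac1L\int q\Psi h\,U\cdot\nabla\Lambda\,dx+\int q\,v\cdot\nabla(r^2\vartheta)\,dx\\
&+\mu\int q\,\Delta_5\vartheta\,dX+\mu\int_\Gamma r^2q\,\partial_n\vartheta .
\end{split}
\end{equation}
In $B_{R_0}$ we have $|\nabla\vartheta|+\rho|\nabla^2\vartheta|\le C$, because $\chi_0\le C\rho$. Outside $B_{R_0}$ we have $|\Delta_5\vartheta|\le CL^{-1}e^{-c|x|/L}$. Hence the last two terms are at most $C\mu(b+m)\le C\delta m$.

For the second term, let $w=u[\vartheta]$. This field is divergence-free and tangent to $\Gamma$, and
\[
|\nabla w|\le C\big(|\nabla\vartheta|+r|\nabla^2\vartheta|\big)\le C\jx^{-4}+CL^{-1}e^{-c|x|/L}.
\]
A direct computation gives $q\,v\cdot\nabla(r^2\vartheta)=(\omega\times v)\cdot w$. Since $\omega=\nabla\times v$, we have $\omega\times v=v\cdot\nabla v-\frac12\nabla|v|^2$. Consequently, by \eqref{EI},
\[
\Big|\int q\,v\cdot\nabla(r^2\vartheta)\,dx\Big|=\Big|\int v\otimes v:\nabla w\,dx\Big|\le C\delta m .
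\]

For the first term, note that the set $\{\rho\le\mu^{1/6}\}$ contributes at most $Cb\mu$ to $M$. By Lemma \ref{le-conf}, so does the complement of $\CC$, where $\nabla\Lambda$ is bounded. Elsewhere, $U\cdot\nabla\Lambda\ge c\mu^{\sigma/3}$. Altogether,
\[
M'+\frac{c\mu^{\sigma/3}}L\,M\le C\delta m .
\]
As $M(0)=0$, this implies \eqref{imp}.
\end{proof}

\subsection{The energy}

The factor $\delta$ in \eqref{EI} comes from assumption \eqref{boot}. We now replace it by $\delta_0$ at large scales, using the fact that energy is produced only near the body.

\begin{proposition}\label{prop-en}
For $0\le t\le T$ and $L\ge1/\mu$, we have $E(L)\le C\delta_0mL$.
\end{proposition}

\begin{proof}
Let $N$ be the supremum of $E(L)/L$ over these $t$ and $L$. By \eqref{EI}, $N\le1$. Fix $t_0\le T$ and $L\ge1/\mu$. Let $\eta$ be a smooth radial function, equal to $1$ in $B_1$ and supported in $B_2$. We use the moving cutoff
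\[
h(t,x)=\eta^2\Big(\frac{x-(t-t_0)e_z}L\Big),\qquad t_1\le t\le t_0,\qquad t_1=\max\{0,t_0-3L\}.
\]
Its support lies in $B_{5L}$. If $t_1>0$, the support of $h(t_1,\cdot)$ lies in $\{z\le-L\}$, at distance at least $L/2$ from $\CC$. There $|v|\le CmL^{-2}$, by \eqref{ker-b} and Lemma \ref{le-conf}. If $t_1=0$, then $v(t_1)=0$. In both cases,
\begin{equation}\label{start}
\int h|v|^2dx\Big|_{t=t_1}\le Cm^2/L .
\end{equation}

Let $\xi$ be the decaying solution of $\Delta\xi=v\cdot\nabla h$ in $\Omega$ with $\partial_n\xi=0$. Writing $\xi$ as a Newtonian potential plus a harmonic correction, we obtain the standard estimate
\[
\|\nabla\xi\|_6+\|\nabla^2\xi\|_2\le C\|v\cdot\nabla h\|_2\le C(N/L)^{1/2}.
\]
As $\xi$ is harmonic outside $B_{5L}$, it follows that $|\nabla^2\xi|\le CN^{1/2}L|x|^{-3}$ for $|x|\ge10L$.

Up to a gradient, $\partial_tv+u\cdot\nabla v+v\cdot\nabla U+\mu\nabla\times\omega$ vanishes. We test this with $hv-\nabla\xi$, which is divergence-free and tangent to $\Gamma$:
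\begin{equation}\label{loc-en}
\begin{split}
\frac12\frac d{dt}\int h|v|^2={}&\frac12\int|v|^2(u-e_z)\cdot\nabla h-\int h\,(v\cdot\nabla U)\cdot v-\mu\int hv\cdot(\nabla\times\omega)\\
&-\int v\otimes v:\nabla^2\xi+2\int(v\cdot\nabla U)\cdot\nabla\xi+\mu\int_\Gamma(\omega\times n)\cdot\nabla\xi .
\end{split}
\end{equation}
Here we have used that $\int(U\cdot\nabla v)\cdot\nabla\xi$ and $\int(v\cdot\nabla U)\cdot\nabla\xi$ both equal $-\int U\otimes v:\nabla^2\xi$.

By \eqref{near} and \eqref{boot}, the first two terms are at most $C\delta_0m+C\delta N$. After integration by parts and Young's inequality, the third is at most
\[
C\mu L^{-2}E(5L)+\mu\int_\Gamma|\omega||v|\le C\mu N+C\mu b\delta_0 .
\]
Splitting at $|x|=10L$, we bound the fourth by $C\delta N+CN^{3/2}/L$. Since $\|v\cdot\nabla U\|_{6/5}^2\le C\delta_0m$ by \eqref{near}, the last two terms are at most
\[
C\big((\delta_0m)^{1/2}+\mu b\big)(N/L)^{1/2}\le C\delta_0m+C\mu N .
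\]
We integrate over $[t_1,t_0]$, use \eqref{start}, divide by $L$, and take the supremum. This yields $N\le C\delta_0m+C\delta N$, and the assertion follows for small $\mu$.
\end{proof}

\subsection{Decay in the far wake}

\begin{lemma}\label{le-nash}
If $\mu L\ge\mu^{-12\sigma}$, then $q\le CmL(\mu L)^{-9/4}$ for $L/2\le|x|\le2L$ and $0\le t\le T$.
\end{lemma}

\begin{proof}
Since $u$ is bounded, the functions $e^{C_1t\pm\jx}$ are supersolutions of $\partial_t+\LL$ for some constant $C_1$. Fix $t_0\le T$, and let $t_1=\max\{0,t_0-L/(4C_1)\}$. Let $f$ solve $\partial_tf+\LL f=0$ on $[t_1,t_0]$, with zero boundary values and $f(t_1)=q(t_1)\mathbf 1_{B_{4L}}$. Then $0\le f\le q$, and comparison gives
\[
f\le Cb\,e^{17L/4-\jx},\qquad q-f\le Cb\,e^{L/4}\big(e^{-\jx}+e^{\jx-4L}\big).
\]
Thus $\int f\Psi\,dx\le CmL$ throughout $[t_1,t_0]$, and $q-f\le Cb\,e^{-L/4}$ on the shell. It remains to estimate $f(t_0)$. We may assume $t_1>0$, since otherwise $f=0$.

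Extend $f$ by zero, and divide $\R^3$ into cubes of side $\lambda=(\mu L)^{3/7}$. As $\lambda$ is large, $\Psi\ge c\lambda^2$ on at least half of each cube. Poincar\'e's inequality in each cube then gives
\[
\|f\|_2^2\le C\lambda^2\|\nabla f\|_2^2+C\lambda^{-7}(mL)^2 ,
\]
with norms taken with respect to $dx$. The drift is divergence-free and $\int r^{-1}\partial_r(f^j)\,dx\le0$. Hence
\begin{equation}\label{Lp}
\frac d{dt}\int f^jdx\le-2\mu\int|\nabla f^{j/2}|^2dx\qquad\text{for }j\ge2 .
\end{equation}
Taking $j=2$, we find that, at the midpoint of $[t_1,t_0]$,
\[
\|f\|_2^2\le Cb^2L^3e^{-c(\mu L)^{1/7}}+C(mL)^2(\mu L)^{-3}\le C(mL)^2(\mu L)^{-3}.
\]
The exponential term has been absorbed because $mL\ge1$, while $b$ and $L$ are bounded by fixed powers of $\mu L$.

Nash's iteration of \eqref{Lp} gives $\|f(t+t')\|_\infty\le C(\mu t')^{-3/4}\|f(t)\|_2$, with a constant independent of the drift (cf. \cite{FS}). Applying this on the second half of the interval completes the proof.
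\end{proof}

\section{Inviscid limit as $\mu\to0$ for all time}

We can now prove \eqref{main-1}. The drag on the body is
\[
F(t)=\int_\Gamma(-pn+2\mu\,Du\,n)\cdot e_z .
\]

\begin{theorem}\label{th-global}
Let $0<\sigma\le1/600$. There are $\mu_0>0$ and $C>0$, depending only on $K$ and $\sigma$, with the following property. If $\mu\le\mu_0$ and $\mu^\sigma\le\zeta\le\infty$, then problem \eqref{NS}--\eqref{IC} has a unique global solution in the class of Lemma {\rm\ref{le-local}}, and
\begin{equation}\label{glob}
|u(t,x)-U(x)|\le\min\big\{\mu^\sigma,\ C\mu^{1/6-2\sigma}\jx^{2/5}\big\}\,|U(x)|
\end{equation}
for all $t\ge0$ and $x\in\overline\Omega$. In particular, the flow is attached at all times. Furthermore,
\begin{equation}\label{drag}
\sup_{t>0}\Big|F(t)-\mu\int_\Gamma\Big(2\kappa+\frac1\zeta\Big)|U|^2\Big|\le C\mu^{7/6-4\sigma}.
\end{equation}
\end{theorem}

\begin{proof}
Here $b\le2\mu^{-\sigma}$, $m\le2\mu^{1-2\sigma}$, and $\delta_0\le2\mu^{1/6-2\sigma}$. Suppose that \eqref{boot} holds on $[0,T]$. Proposition \ref{prop-imp} improves the second inequality in \eqref{boot} by the factor $C\mu^{2\sigma/3}$. We claim that the first one improves to
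\begin{equation}\label{claim}
|v|\le C\mu^{2\sigma}|U| .
\end{equation}
In $B_{R_0}$ this follows from \eqref{near}. Let $|x|=L\ge R_0$, and set $L_0=\mu^{-1-12\sigma}$. We distinguish three cases.

If $L\ge L_0$, then Lemma \ref{le-nash} and \eqref{far} give
\[
|v(x)|\le Cm+CmL(\mu L)^{-27/20}=Cm+C\frac m\mu(\mu L)^{-7/20}\le C\mu^{2\sigma}.
\]

If $L\le L_0$, then $Q\le C\mu^{-\sigma}$ and $J\le C\mu^{-14\sigma}$ in \eqref{far}. When $r\ge\mu^{-19\sigma}$, the second expression in the minimum gives $|v(x)|\le C\mu^{2\sigma}$.

Finally, let $L\le L_0$ and $r\le\mu^{-19\sigma}$. Then $|\omega|\le C\mu^{-20\sigma}$ in $B_1(x)$. Proposition \ref{prop-en} gives $E(2L_0)\le C\mu^{1/6-16\sigma}$. We apply the interior estimate for divergence-free fields in the ball of radius $\lambda=\mu^{22\sigma}$:
\[
|v(x)|\le C\lambda^{-3/2}\|v\|_{L^2(B_\lambda(x))}+C\lambda\|\omega\|_{L^\infty(B_\lambda(x))}\le C\mu^{1/12-41\sigma}+C\mu^{2\sigma}.
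\]
Since $43\sigma<1/12$, this proves \eqref{claim}.

The constants are independent of $T$, and $v=0$ initially. By continuity and Lemma \ref{le-local}, the solution is global and satisfies \eqref{boot} for all time, provided that $\mu$ is small. Together with \eqref{near}, this proves \eqref{glob}.

It remains to compute the drag. Integration by parts gives $2\int|Du|^2=\int|\omega|^2+2\int_\Gamma\kappa|u|^2$. Thus the energy identities for $u-e_z$ and for $v$ read
\begin{align*}
\frac12\frac d{dt}\|u-e_z\|_2^2+\mu\|\omega\|_2^2+\mu\int_\Gamma\beta|u|^2&=F,\\
\frac12\frac d{dt}\|v\|_2^2+\mu\|\omega\|_2^2+\mu\int_\Gamma\beta\,u\cdot v&=-\int(v\cdot\nabla U)\cdot v .
\end{align*}
The field $U-e_z$ is a gradient in $L^2$ and is orthogonal to $v$. Hence the two time derivatives are equal, and
\[
F=\mu\int_\Gamma\beta\,u\cdot U-\int(v\cdot\nabla U)\cdot v .
\]
By \eqref{near}, this differs from $\mu\int_\Gamma\beta|U|^2$ by at most $C\delta_0m$, which gives \eqref{drag}.
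\end{proof}

On a long but finite time interval, the slip length may be much smaller.

\begin{theorem}\label{th-long}
Let $0<\sigma\le1/600$, let $\mu\le\mu_0(K,\sigma)$, and let $\zeta\ge\mu^{1/6-4\sigma}$. Then the solution of \eqref{NS}--\eqref{IC} exists and satisfies $|u-U|\le\mu^\sigma|U|$ in $\Omega$ for $0\le t\le\mu^{-7/12}$.
\end{theorem}

\begin{proof}
We use the same continuity argument. By \eqref{imp}, $J\le Cmt$ in \eqref{far}. Hence \eqref{near} in $B_{R_0}$ and \eqref{far} outside it give
\[
|v|/|U|\le C\delta_0+Cb(\mu^{1-\sigma}t)^{2/5}\le C\mu^{3\sigma}.\qedhere
\]
\end{proof}

\section{Steady solutions and the critical slip length}

In this section we show that the exponent $1/6$ is the threshold for attached steady flows near $U$. A steady solution means a smooth time-independent solution of \eqref{NS}--\eqref{BC}, axisymmetric and without swirl, which tends to $e_z$ uniformly at infinity.

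\subsection{Construction of attached solutions}

\begin{theorem}\label{th-att}
There are $\mu_0,C_*,C>0$, depending only on $K$, such that for $\mu\le\mu_0$ and $C_*\mu^{1/6}\le\zeta\le\infty$ there is a steady solution with
\[
|u-U|\le C\Big(1+\frac1\zeta\Big)\mu^{1/6}|U|\le\frac12|U|\qquad\text{in }\overline\Omega .
\]
This solution is attached and has no closed streamlines.
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the set of continuous axisymmetric functions on $\overline\Omega$ with
\[
0\le q\le Mb(1+\Psi/\ve)^{-5/4},
\]
endowed with locally uniform convergence. The constant $M$ is fixed below. For $q\in\mathcal S$, define $\chi$, $\psi$, and $u$ by \eqref{BS}. Lemma \ref{le-layer} gives $|v|\le\delta|U|$, where now $\delta=CMb\mu^{1/6}$. We assume that $\delta$ is smaller than a constant depending only on $K$. Then $\psi\approx\Psi$ and $0\le\beta\partial_n\chi\le Cb$.

We construct a supersolution of $\LL$. For large constants $\varphi_0$ and $A$, put $W=\ve+8\mu(\varphi-\varphi_0)$ and
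\[
B=\begin{cases}e^{A(\varphi-\varphi_0)}(1+\psi/\ve)^{-3}&\text{if }\varphi\le\varphi_0,\\
(\ve/W)^{5/4}(1+\psi/W)^{-3}&\text{if }\varphi\ge\varphi_0 .\end{cases}
\]
Regarding $B$ as a function of $(\varphi,\psi)$ and using \eqref{Lpsi}, we have
\begin{align*}
\LL B={}&B_\varphi(u\cdot U-\mu\Delta_5\varphi)-\mu B_\psi(r^2q+4u_z)\\
&-\mu\big(B_{\psi\psi}r^2|u|^2+2B_{\varphi\psi}\nabla\varphi\cdot\nabla\psi+B_{\varphi\varphi}|U|^2\big).
\end{align*}
The term containing $q$ is nonnegative, and $\Delta_5\varphi=2U_r/r$ is bounded.

In $\{\varphi\ge\varphi_0\}$, the quantities $u\cdot U$, $u_z$, $|u|$, and $r^2/(2\psi)$ are as close to $1$ as we wish, if $\varphi_0$ is large and $\delta$ is small. With $\alpha=\psi/(W+\psi)$, the leading part of $W\LL B/(\mu B)$ is
\[
(-10+24\alpha)+12(1-\alpha)-24\alpha(1-\alpha)=2-12\alpha+24\alpha^2\ge\tfrac12 .
\]
The terms with $\Delta_5\varphi$, $B_{\varphi\psi}$, and $B_{\varphi\varphi}$ contribute $O(\mu^{3/4})$. Hence $\LL B\ge0$ in this region.

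In $\{\varphi\le\varphi_0\}$, we use $\ve r\le C(\ve+\psi)$ to obtain
\[
\LL B/B\ge\big(A/2-C-CA^2\ve\big)|U|^2-C\ve|U|-CA\mu .
\]
If $A$ is large and $\mu$ is small, this is nonnegative wherever $|U|\ge\mu^{1/4}$. Across $\{\varphi=\varphi_0\}$, the function $B$ is continuous and $B_\varphi$ jumps downwards, so $B$ remains a supersolution. Finally, $B\ge c$ on $\Gamma$ and on $\{|U|\le\mu^{1/4}\}$. Therefore $\bar B=\min\{1,CB\}$ is a supersolution in all of $\Omega_5$ and equals $1$ on $\Gamma$. It tends to zero at infinity and satisfies $\bar B\le C(1+\Psi/\ve)^{-5/4}$. These constants do not depend on $M$.

By exhaustion and the maximum principle, the linear problem
\[
\LL\tilde q=0,\qquad\tilde q|_\Gamma=\beta\partial_n\chi,\qquad\tilde q\to0\ \text{ at infinity}
\]
has a unique solution, and $0\le\tilde q\le Cb\bar B$. We now fix $M$ so that $\tilde q\in\mathcal S$, and then choose $C_*$ and $\mu_0$ so that $\delta$ is small.

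The drift and the boundary values are locally bounded in a H\"older space, uniformly on $\mathcal S$. Hence the map $q\mapsto\tilde q$ has precompact image. It is continuous by the uniqueness just stated. The Schauder-Tychonoff theorem gives a fixed point, which is smooth by elliptic regularity. Proposition \ref{prop-red} and Lemma \ref{le-layer} complete the proof.
\end{proof}

\subsection{Separation below the critical slip length}

\begin{theorem}\label{th-sep}
There are $\mu_0,c_*,\delta_*>0$, depending only on $K$, with the following property. If $\mu\le\mu_0$ and
\[
0<\zeta\le c_*\mu^{1/6}|\log\mu|^{-2},
\]
then no steady solution with $\|u-U\|_{L^\infty(\Omega)}\le\delta_*$ is attached.
\end{theorem}

\begin{proof}
Suppose that $\psi\ge0$. Then $q=\beta\partial_n\chi\ge0$ on $\Gamma$. Since $u\to e_z$, interior regularity gives $q\to0$ at infinity. Two applications of the maximum principle yield
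\begin{equation}\label{signs}
q\ge0,\qquad0\le\chi\le\chi_0 .
\end{equation}
Put $b'=\min\{1/\zeta,\mu^{-1/4}\}$. We shall prove that $b'\mu^{1/6}\le C|\log\mu|^2$, which is a contradiction if $c_*$ and $\mu_0$ are small. The small constants $\gamma$, $\tau$, $\delta_*$, and $\mu_0$ are chosen in this order. The constants $C$ and $c$ in Steps 1 and 2 do not depend on $\tau$.

Let $\tau_0=-\varphi(P_-)/2$ and $\tau<\tau_0/4$. We take $\delta_*\le\tau$ so small that $|u-U|\le\frac12|U|$ in $\{-\tau_0\le\varphi\le-\tau/2\}$ and in $\{\varphi\ge\tau/2\}$.

\smallskip
\emph{Step 1. The incoming vorticity.} On the part of $\Gamma$ in the strip $\{-\tau_0\le\varphi\le-\tau/2\}$, we have $q\ge\frac12\beta\partial_n\chi_0\ge c_0b'$, where $c_0$ depends only on $K$. Choose a smooth function $h$ with values in $[1-\gamma,1]$ such that
\[
h(-\tau_0)=h(-\tau/2)=1,\qquad h(-\tau)=1-\gamma,
\]
with $|h'|\le C\gamma$ on $[-\tau_0,-\tau_0/2]$ and $h'\ge0$ on $[-\tau_0/2,-\tau/2]$. Let
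\[
B=c_0b'\big(e^{-\psi/\ve}-h(\varphi)\big).
\]
Then $B\le q$ on the boundary of the strip and wherever $\psi\ge\ve$.

Suppose that $B-q$ has a positive maximum in the strip. At that point, $e^{-\psi/\ve}\ge1/2$ and $\ve q\le C\mu^{1/4}$. By \eqref{psi-comp}, the point is close to $\Gamma$. From \eqref{Lpsi},
\[
\LL B/(c_0b')\le-\tfrac12r^2|u|^2-h'\,u\cdot U+o(1)\qquad\text{as }\mu\to0 .
\]
Here $r|u|$ has a positive lower bound depending on $\tau$. Where $h'<0$, it has one independent of $\tau$. Thus $\LL B<0$ if $\gamma$ is a small constant depending only on $K$. This is impossible at a maximum of $B-q$. Hence $B\le q$, and in particular
\begin{equation}\label{inflow}
q\ge4k\quad\text{on }\{\varphi=-\tau,\ \psi\le\psi_1\},\qquad\text{where }\ \psi_1=\frac{\gamma\ve}2,\quad k=\frac{c_0\gamma b'}8 .
\end{equation}

\smallskip
\emph{Step 2. A ridge of vorticity around the rear pole.} Consider
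\[
D=\{|\varphi|\le\tau,\ \Psi\le\tau^{3/2}\},\qquad D'=\{-\tau\le\varphi\le2\tau,\ \Psi\le\tau^{3/2}\}.
\]
By Lemma \ref{le-pot}, these sets lie within distance $C\sqrt\tau$ of the origin. There $|u|\le C\sqrt\tau$ and $|\psi-\Psi|\le C\delta_*\tau$. In particular, $\psi>\psi_1$ on their sides $\{\Psi=\tau^{3/2}\}$. We claim that the two sides $\{\varphi=\pm\tau\}$ of $D$ are joined by a meridian curve in the set
\[
\mathcal A=\{x\in D:\ q>k,\ \psi_1/2<\psi<\psi_1\}.
\]

Let $f=f_0(\psi/\psi_1)$, where $f_0\ge0$ is smooth and is positive exactly on $(1/2,1)$. In the meridian plane, $\nabla\cdot(r^{-1}\nabla\psi)=rq\ge0$. Test this inequality with $\min\{\psi,\psi_1\}$ times a cutoff on the scale $\sqrt\tau$ that equals $1$ on $D'$. Since $|\nabla\psi|=r|u|$, we obtain
\[
\int_{D'\cap\{\psi<\psi_1\}}r^{-1}|\nabla\psi|^2\,dr\,dz\le C\tau\psi_1,\qquad\text{so that}\qquad\int_{D'}|\nabla f|^2dx\le\frac{C\tau^2}{\psi_1}.
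\]
By \eqref{signs}, $r^2\ge\psi_1$ on the support of $f$. Thus $\int_{D'}f^2r^{-2}dx\le C|\log\mu|$.

Let $\eta=\eta(\varphi)$ be smooth and nonincreasing, equal to $1$ for $\varphi\le\tau$ and to $0$ for $\varphi\ge2\tau$. Put $\tilde q=(3k-q)_+$. We multiply the equation $u\cdot\nabla q=\mu(\Delta q+\frac2r\partial_rq)$ by $-\tilde qf^2\eta^2$ and integrate over $D'$. There are no boundary terms, by \eqref{inflow}. As $u\cdot\nabla f=0$, the transport term equals $-\frac12\int\tilde q^2f^2(\eta^2)'u\cdot U\ge0$. Hence, for small $\mu$,
\begin{equation}\label{cacc}
\int_D|\nabla\tilde q|^2f^2dx\le Ck^2\int_{D'}\Big(|\nabla f|^2+f^2|\nabla\eta|^2+\frac{f^2}{r^2}\Big)dx\le\frac{Ck^2\tau^2}{\psi_1}.
\end{equation}

Let $\mathcal A_0$ be the component of $\mathcal A$ containing the connected set $\{\varphi=-\tau,\ f>0\}$. Suppose that $\mathcal A_0$ does not meet $\{\varphi=\tau\}$. Let $\Theta(q)=\Theta_0(q/k)$, where $\Theta_0$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. Multiply the equation for $q$ by $\Theta'(q)f^2$ and integrate over $\mathcal A_0$. The only boundary term is the convective flux through $\{\varphi=-\tau\}$, where $\Theta=1$ and $\Theta'=0$. Using \eqref{cacc}, we obtain
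\[
c\psi_1\le2\pi\int f^2d\psi\le C\mu\int_D\Big(\frac{|\nabla\tilde q|^2f^2}{k^2}+|\nabla f|^2+\frac{f^2}{r^2}\Big)dx\le\frac{C\mu\tau^2}{\psi_1}.
\]
This means $\gamma^2\le C\tau^2$, which is false for small $\tau$. We fix such a $\tau$, and the claim is proved.

\smallskip
\emph{Step 3. A lower bound beneath the ridge.} We may take the curve to be simple and to meet the sides of $D$ only at its ends. Let $D_0$ be the part of $D$ between this curve and $\{\Psi=0\}$. Regarded as a subset of $\Omega_5$, it is bounded by the ridge, by a piece of $\Gamma$, and by pieces of $\{\varphi=\pm\tau\}$. On all of these, $\psi\le\psi_1$. The piece of $\{\varphi=\tau\}$ lies in $\{z\ge z_1\}$, for some $z_1\in(0,1)$ depending only on $\tau$ and $K$.

By Lemma \ref{le-pot}, $u_z\ge-\delta_*$ everywhere. If $\delta_*$ is small, then also $u_z\ge c_1>0$ for $z\ge z_1/2$, with $c_1$ independent of $\delta_*$. Let $a(z)=-\delta_*$ for $z<z_1/2$ and $a(z)=c_1$ otherwise. Define $Z(z)$ for $z\ge-1$ by
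\[
\mu Z''=aZ',\qquad Z(-1)=0,\qquad Z(z_1)=1 .
\]
Then $Z'>0$ and $\LL Z=(u_z-a)Z'\ge0$. If $\delta_*\le c_1z_1/8$, the explicit formula for $Z'$ shows that $Z\le e^{-c/\mu}$ on $[-1,z_1/2]$.

By \eqref{Lpsi} and \eqref{signs}, $\psi+4\mu z$ is a subsolution of $\LL$. It is nonpositive on $\Gamma$, because $K\subset\{z\le0\}$. It is at most $2\psi_1$ on the rest of $\partial D_0$. The maximum principle, together with \eqref{inflow} and Step 2, gives
\begin{equation}\label{lower}
q\ge A\big(\psi+4\mu z-2\psi_1Z\big)\quad\text{in }D_0,\qquad A=\frac k{2\psi_1}\approx\frac{b'}\ve .
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} Near the origin, $\psi\le\Psi\le C|x|^3$. Hence $\psi\le\psi_1/2$ in $\Omega\cap B_R$, where $R=c\mu^{1/6}$ with $c$ small. This connected set misses the ridge and therefore lies in $D_0$.

Let $\mathcal B\subset\Omega_5\cap B_R$ be a ball of radius $R/4$ centered at a point with $r=z=R/2$. In $\mathcal B$ we have $r,z\ge R/4$ and $0\le\chi\le CR$. By \eqref{lower},
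\[
\Delta_5\chi\ge\frac{AR^2}{16}\,\chi+\frac{A\mu R}2\qquad\text{in }\mathcal B .
\]
The first term and comparison with a radial solution give $\chi\le CRe^{-c\sqrt AR^2}$ in the concentric ball $\frac12\mathcal B$. The second term and the mean value formula give $\sup_{\frac12\mathcal B}\chi\ge cA\mu R^3$, because $\chi\ge0$ at the center. Therefore
\[
e^{c\sqrt AR^2}\le\frac C{A\mu R^2}\le\frac C\mu .
\]
Since $AR^4\approx b'\mu^{1/6}$, we conclude that $b'\mu^{1/6}\le C|\log\mu|^2$.
\end{proof}

After $C_*$ is increased, the solutions of Theorem \ref{th-att} satisfy $\|u-U\|_\infty\le\delta_*$. The two theorems thus concern the same class of flows, and they locate its threshold up to the factor $|\log\mu|^2$.

\begin{remark}
Theorem \ref{th-sep} does not decide whether steady solutions with a small eddy can still converge to $U$ below the threshold. We have not optimized the number $1/600$ in Theorem \ref{th-global}, and we do not know whether that theorem holds in the whole range of Theorem \ref{th-long}. The proofs use the axial symmetry and the sign of the vorticity in an essential way. They say nothing about stability under perturbations that break the symmetry, or about the inviscid limit with the no-slip condition.
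\end{remark}

\end{document}
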